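\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[english]{babel}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{\mathbb R}
\def\cE{\mathcal E}
\def\eps{\varepsilon}
\def\div{\operatorname{div}}
\def\cof{\operatorname{cof}}
\def\osc{\operatorname{osc}}
\def\ind{\operatorname{ind}}
\def\dist{\operatorname{dist}}
\def\tr{\operatorname{tr}}
\def\one{\mathbf 1}
\numberwithin{equation}{section}

\title{\sc Higher differentiability and smoothness for minimizers\\ of planar neo-Hookean energies
\footnotetext{\hspace{-0.35cm}
2020 \emph{Mathematics Subject Classification}. 35B65, 35J47, 49N60, 74B20.
\endgraf
{\it Key words and phrases}. Nonlinear elliptic systems, higher differentiability, polyconvexity, nonlinear elasticity, area-preserving maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

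\begin{document}
\maketitle

\begin{abstract}
We consider maps between planar domains that minimize
$$\int \tfrac12|Du|^2+h(\det Du)$$
with $h$ convex. If $h$ is finite and smooth, we prove that all local minimizers are smooth. If $h$ is analytic on $(0,\infty)$ and blows up at $0$, or if $h$ encodes the constraint $\det Du=1$, we prove that a local minimizer is analytic with positive Jacobian exactly where it is locally injective, and that this happens almost everywhere. In particular, area-preserving minimizers of the Dirichlet energy with homeomorphic boundary data are analytic diffeomorphisms. No smallness, growth or a priori regularity is assumed. The proofs rest on a second order inequality which takes the place of monotonicity.
\end{abstract}

\section{Introduction}

This paper is about the differentiability of minimizers of the neo-Hookean energy
\begin{equation}\label{energy}
\cE_h(u;\Omega)=\int_\Omega \tfrac12|Du|^2+h(\det Du),
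\end{equation}
where $\Omega\subset\R^2$ is a domain and $u:\Omega\to\R^2$. The function $h$ is of one of the following types:
\begin{enumerate}
\item[(H1)] $h:\R\to\R$ is convex and $C^\infty$;
\item[(H2)] $h$ is convex and real analytic on $(0,\infty)$, $h(0^+)=\infty$, and $h=\infty$ on $(-\infty,0]$;
\item[(H3)] $h(1)=0$, and $h=\infty$ elsewhere.
\end{enumerate}
The last two are the basic models of compressible and incompressible planar elasticity. A \emph{local minimizer} is a map $u\in W^{1,2}_{loc}$ such that $\cE_h(u;D)<\infty$ and $\cE_h(u;D)\le\cE_h(v;D)$ for all open $D\Subset\Omega$ and all $v\in u+W^{1,2}_0(D)$. Formally, it solves the elliptic system
\begin{equation}\label{EL}
\div\,(Du+\sigma\cof Du)=0,
\end{equation}
where $\sigma=h'(\det Du)$ under (H1) and (H2), while $\sigma$ is a Lagrange multiplier under (H3).

\medskip\noindent
For an equation $\div\mathcal A(x,Du)=\div G$, extra derivatives of $Du$ are normally obtained from the strong monotonicity of $\xi\mapsto\mathcal A(x,\xi)$, which makes differences of solutions solve a coercive equation. This is how Bais\'on, Clop, Giova, Orobitg and Passarelli di Napoli \cite{BCGOP} transfer Besov regularity from the data to the gradient. Natural vectorial energies such as \eqref{energy} are polyconvex rather than convex, and the method breaks down even for smooth autonomous integrands. Solutions of polyconvex Euler--Lagrange systems can be nowhere $C^1$ \cite{Sz}. Minimizers are smooth off a closed null set under polynomial growth assumptions \cite{Ev}, and De Filippis, Kristensen, Mingione and Strong \cite{DKMS} recently proved that this set has less than full dimension. It need not be empty in two variables: Guerra and Tione \cite{GT} found a smooth strongly polyconvex functional with a singular minimizer $\R^2\to\R^6$.

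\medskip\noindent
For \eqref{energy} itself, the picture has been the following.
\begin{itemize}
\item Under (H1), if $\osc h'<2$ then the integrand is convex up to a null Lagrangian, and monotonicity is available. Without such a restriction, Fusco and Hutchinson \cite{FH} proved continuity and partial regularity for the model $h(t)=t^2$.
\item Under (H2), Bauman, Owen and Phillips found maximum principles and a priori bounds for classical solutions \cite{BOP1}, and an equilibrium which is singular at a branch point \cite{BOP2}. Whether minimizers in elasticity are smooth, satisfy the Euler--Lagrange system, and have Jacobian bounded away from zero are well-known questions of Ball \cite{Ball}.
\item Under (H3), Evans and Gariepy \cite{EG} proved partial regularity for Lipschitz minimizers satisfying a nondegeneracy condition. Chaudhuri and Karakhanyan \cite{CK} derived \eqref{EL} under additional Sobolev regularity.
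\end{itemize}
We settle the question of interior regularity in the three cases.

\begin{thm}\label{main1}
If $h$ satisfies {\rm(H1)}, then every local minimizer of $\cE_h$ belongs to $C^\infty(\Omega)$.
\end{thm}

\noindent
Under (H2) or (H3), maps of finite energy have positive Jacobian almost everywhere, and so they are continuous \cite{VG}. Let $\Sigma$ be the \emph{branch set} of $u$, that is, the closed set of points having no neighborhood on which $u$ is injective. At such a point $u$ cannot be $C^1$ with positive Jacobian. This turns out to be the only obstruction.

\begin{thm}\label{main2}
Let $h$ satisfy {\rm(H2)} or {\rm(H3)}, and let $u$ be a local minimizer of $\cE_h$.
\begin{itemize}
\item[(a)] In $\Omega\setminus\Sigma$ the map $u$ is real analytic, $\det Du>0$, and \eqref{EL} holds with $\sigma$ analytic.
\item[(b)] $|\Sigma|=0$. If $D\Subset\Omega$ is open, then $u(\Sigma\cap D)\setminus u(\partial D)$ is locally finite in $\R^2\setminus u(\partial D)$, and each of its points $y$ satisfies $\deg(u,D,y)\ge2$.
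\item[(c)] Under {\rm(H3)}, $\Sigma$ is discrete.
\end{itemize}
\end{thm}

\noindent
Branch points do occur. Under (H3) they are forced by the boundary values of $z^2/(\sqrt2|z|)$ on the unit circle. For the boundary data of elasticity we obtain the following.

\begin{thm}\label{main3}
Let $h$ satisfy {\rm(H2)} or {\rm(H3)}. Let $\Omega$ be a bounded Lipschitz domain, let $u_0$ be a homeomorphism of finite energy defined on a neighborhood of $\overline\Omega$, and set $\Omega'=u_0(\Omega)$. Then $\cE_h(\cdot\,;\Omega)$ has minimizers in $u_0+W^{1,2}_0(\Omega)$, and each of them is an analytic diffeomorphism of $\Omega\setminus\Sigma$ onto $\Omega'$. Moreover $\Sigma=\Omega\cap u^{-1}(\partial\Omega')$. Under {\rm(H3)} this set is empty.
\end{thm}

\noindent
Under (H2) we do not exclude that a null set of interior points is pressed into $\partial\Omega'$. We make no claim about regularity up to $\partial\Omega$, or about other polyconvex energies.

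\medskip\noindent
Our main tool is an identity which yields second derivatives although the system is not monotone. We write $S=\frac12|Du|^2$, $J=\det Du$ and $\nabla^\perp=(\partial_2,-\partial_1)$.

\begin{thm}\label{tool}
Let $h$ be smooth, and let $u$ be a smooth solution of \eqref{EL} with $\sigma=h'(J)$ and $J>0$. Let $Du=R_\alpha U$ be the polar decomposition, where $R_\alpha$ is the rotation by the angle $\alpha$. Set $P=Jh'(J)-h(J)$ and $(b_{jk})=\cof U/\tr U$. Then
$$\div\big(\nabla(S+P)+2P\,\nabla^\perp\alpha\big)=2\sum_{j,k}b_{jk}\big(\partial_jDu:\partial_kDu+h''(J)\,\partial_jJ\,\partial_kJ\big).$$
\end{thm}

\noindent
The quantity $S+P$ comes from \cite{BOP1}, where it is shown to obey a maximum principle, and where the minimum principle for $J$ that we use at the end is also proved. The rotation term is what produces a coercive divergence. When $J=1$, the matrix $(b_{jk})$ is the inverse metric of the graph of $u$, which drives the mean curvature flow of area-preserving maps studied by Wang \cite{Wa}.

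\medskip\noindent
An a priori identity does not by itself say anything about rough minimizers, since these need not be unique and the usual regularizations destroy the identity. We overcome this by a continuity method, carried out on the class of all local minimizers at once. We then localize the identity to superlevel sets of $S+P$. This gives estimates that survive when $h$ becomes singular, and leads to partial regularity. Finally, the image of the singular set is shown to miss almost every circle, and a degree argument removes the singularities that carry no branching.

\medskip\noindent
Section \ref{prelim} collects notation and regularity criteria. Section \ref{apriori} contains the differential inequalities and the proof of Theorem \ref{tool}. The continuity method is in Section \ref{contin}. Theorem \ref{main1} is proved in Section \ref{sect1}, and Theorems \ref{main2} and \ref{main3} in Section \ref{sect2}.

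\section{Notation and Preliminary Results}\label{prelim}

The letters $c$ and $C$ stand for positive constants that may change from line to line. We identify $\R^2$ with $\mathbb C$ when convenient, so that $J=|u_z|^2-|u_{\bar z}|^2$. We often use that, for $a,b\in W^{1,2}_{loc}$,
\begin{equation}\label{jac}
\div(a\nabla^\perp b)=\partial_1a\,\partial_2b-\partial_2a\,\partial_1b\qquad\text{in the sense of distributions.}
\end{equation}

\subsection{Approximating energies}\label{approx}

Since $\int_DJ$ is constant on $u+W^{1,2}_0(D)$, we may subtract an affine function from $h$. We assume that $h(0)=h'(0)=0$ under (H1), and $h(1)=h'(1)=0$ under (H2). Thus $h\ge0$. Jacobians converge as distributions along weakly convergent sequences in $W^{1,2}$. Hence $\int_Dh(J)$ is weakly lower semicontinuous for every nonnegative, convex and lower semicontinuous $h$.

We call $h$ \emph{mild} if it is nonnegative, convex and $C^\infty$ on $\R$, and $h''$ has compact support. In each of our three cases we fix mild functions $h_j\uparrow h$ as follows.
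\begin{itemize}
\item Under (H1) or (H2), $h_j''=\phi_jh''$ and $h_j$ is normalized like $h$. Here $0\le\phi_j\le1$ is an increasing sequence in $C_c^\infty(\R)$, respectively $C^\infty_c(0,\infty)$, which eventually equals $1$ on each compact subset.
\item Under (H3), $h_j=jh_1$, where $h_1(1)=h_1'(1)=0$ and $\{h_1''>0\}=(\frac12,2)$.
\end{itemize}
Under (H2) and (H3), each $h_j$ is affine on a neighborhood of $(-\infty,0]$.

\subsection{Regularity criteria}

We need the $\eps$-regularity theorem for quasiconvex integrals, in its local form.

\begin{lem}\label{epsreg}
Let $0<\nu\le\frac12$, $|\xi_0|\le L$, and let $F\in C^3(\R^{2\times2})$ satisfy $|DF(\xi)|\le L(1+|\xi|^5)$, $\|F\|_{C^3(B(\xi_0,1))}\le L$ and
$$\int F(\xi+D\varphi)-F(\xi)\ge\nu\int|D\varphi|^2+|D\varphi|^6\qquad\text{for }|\xi-\xi_0|\le\nu,\ \varphi\in C_c^\infty.$$
There is $\eps_0=\eps_0(\nu,L)>0$ with the following property. If $0\le\kappa\le1$, if $u$ minimizes $\int_{B_1}F(Dv)+\frac\kappa2|v-g|^2$ for its own boundary values, and if
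$$\|Du-\xi_0\|_{L^6(B_1)}+\kappa\|u-g\|_{L^4(B_1)}\le\eps_0,$$
then $u\in C^1(B_{1/2})$.
\end{lem}

\noindent
This is the theorem of Evans \cite{Ev} in the form of Acerbi and Fusco \cite{AF1,AF2}; see \cite{DGG} for a proof with explicit constants and error terms. The excess decay in these proofs uses $F$ only through its Taylor remainders at the averages of $Du$, and these averages stay within $\nu$ of $\xi_0$. The lower order term adds $Cr\kappa^2\|u-g\|_{L^4}^2$ to the excess at scale $r$.

\medskip\noindent
The next criterion needs no growth assumption. Its proof is the implicit function argument of Zhang \cite{Zh}. In the next two lemmas, $h$ satisfies one of (H1)--(H3), and $K$ is a compact set of matrices on which $h\circ\det$ is finite.

\begin{lem}\label{small}
For every $\delta>0$ there is $\delta'>0$ such that the following holds. Let $u$ minimize $\cE_h(\cdot\,;B_1)$ for its own boundary values, and let $\|u-\xi_0x\|_{C^{1,1/2}(\partial B_1)}<\delta'$ for some $\xi_0\in K$. Then $u$ is smooth in $B_1$, $|Du-\xi_0|<\delta$, and \eqref{EL} holds with a smooth $\sigma$ such that $\osc\sigma<\delta$.
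\end{lem}
\begin{proof}
We may take $\delta<1$ and, by compactness, work near a single $\xi_0$. Under (H1) and (H2), the linearization of \eqref{EL} at $\xi_0x$ is the constant coefficient system given by the coercive form $|\eta|^2+h''(\det\xi_0)(\cof\xi_0:\eta)^2$. Under (H3) we take $(v,\sigma)$ with $\int\sigma=0$ as the unknown, and add the equation $\det Dv=\fint\det Dv$. The linearization at $(\xi_0x,0)$ is then a constant coefficient system of Stokes type. Schauder theory (see \cite{GM} for the second case) and the implicit function theorem give a solution $v\in C^{1,1/2}(\overline B_1)\cap C^\infty(B_1)$ with $v=u$ on $\partial B_1$, $|Dv-\xi_0|<\delta$ and $\osc\sigma<\delta$. Under (H3) we have $\det Dv=\fint\det Du=1$.

Put $\varphi=u-v$. In all cases $h(\det Du)\ge h(\det Dv)+\sigma(\cof Dv:D\varphi+\det D\varphi)$. By \eqref{EL} and $\int\det D\varphi=0$,
$$0\ge\cE_h(u)-\cE_h(v)\ge\int\tfrac12|D\varphi|^2+\sigma\det D\varphi\ge\frac{1-\delta}2\int|D\varphi|^2 .$$
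Hence $u=v$.
\end{proof}

\begin{lem}\label{circles}
Let $u$ be a local minimizer in $D$. Let $\psi,X\in W^{1,2}(D)$, with $\psi$ bounded and nonnegative, and suppose that $Du=X\in K$ a.e.\ on $\{\psi>0\}$. Let $B(x_i,r_i)\subset D$ satisfy $r_i\to0$ and $\inf_i\fint_{B(x_i,r_i)}\psi>0$. Then there are radii $cr_i<\rho_i<r_i$ such that, for large $i$, $u$ is a smooth solution of \eqref{EL} in $B(x_i,\rho_i)$. On these balls $\osc Du$, $\osc\sigma$ and $\sup\dist(Du,K)$ tend to $0$.

In particular, under {\rm(H1)} local minimizers in $W^{2,2}_{loc}\cap W^{1,\infty}_{loc}$ are smooth.
\end{lem}
\begin{proof}
For a suitable $c>0$, the radii $\rho\in(cr_i,r_i)$ with $\fint_{\partial B(x_i,\rho)}\psi\ge c$ form a set of measure at least $cr_i$. By Fubini's theorem we can choose $\rho_i$ among them so that the hypotheses and the Sobolev derivatives restrict to $\partial B(x_i,\rho_i)$, and
$$\rho_i\int_{\partial B(x_i,\rho_i)}|\nabla\psi|^2+|\nabla X|^2\le C\int_{B(x_i,r_i)}|\nabla\psi|^2+|\nabla X|^2\longrightarrow0.$$
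For large $i$ it follows that $\psi>0$ on the whole circle. There the tangential derivative of $u$ is given by $X\in K$, and the rescaled $C^{0,1/2}$ seminorm of $X$ tends to $0$. Lemma \ref{small} applies after rescaling and subtracting a constant. For the last assertion take $\psi=1$.
\end{proof}

\section{A priori estimates}\label{apriori}

In this section $h\in C^\infty(\R)$ is convex, $0\le\eps\le1$, $G(S)=S+\eps S^3$ and $\gamma=G'(S)$. We consider a solution $u\in W^{2,2}_{loc}\cap W^{1,\infty}_{loc}$ of
\begin{equation}\label{forced}
\div\big(\gamma Du+h'(J)\cof Du\big)=f,\qquad f\in L^2_{loc}.
\end{equation}
The \emph{pressure} is $P=Jh'(J)-h(J)-c_0$, where $c_0$ is any constant. Its derivative with respect to $J$ is $Jh''(J)$, so it is smallest at $J=0$. We call that value $P_0$, and set
$$Z=S+P,\qquad \zeta=\nabla S-Du^T\Delta u=\sum_i\big(\partial_2u^i\,\nabla^\perp\partial_1u^i-\partial_1u^i\,\nabla^\perp\partial_2u^i\big).$$
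We also use the gradients of two angles. Let $\alpha=\arg u_z$ where $J\ge0$, let $\alpha=\arg(\bar u)_z$ where $J<0$, and let
$$\theta=\tfrac12\arg\big(|\partial_1u|^2-|\partial_2u|^2+2i\,\partial_1u\cdot\partial_2u\big).$$
The fields $V$ and $V_k$ below have the form $\sum a_{ij}(Du)\nabla^\perp\partial_ju^i$ with $a_{ij}$ locally Lipschitz, because the factors in front of the angles vanish to sufficient order where the angles are singular. By \eqref{jac}, their distributional divergences are locally integrable quadratic expressions in $D^2u$. These can be computed pointwise a.e.

Fix a point with $Du\ne0$; a.e.\ on $\{Du=0\}$ we have $D^2u=0$ and there is nothing to prove. Replacing $u$ by $\bar u$ and $h(J)$ by $h(-J)$ if needed, we assume $J\ge0$. After rotating domain and target, $Du=\operatorname{diag}(\lambda_1,\lambda_2)$ with $\lambda_1,\lambda_2\ge0$, in no particular order. Put
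$$T=\lambda_1+\lambda_2,\quad s=\frac{\lambda_1}T,\quad t=\frac{\lambda_2}T,\qquad l=\partial_{11}u^1,\quad m=\partial_{12}u^2,\quad n=\partial_{22}u^1 .$$
Exchanging the indices $1$ and $2$ gives the other three second derivatives. Each quadratic expression below is a term in $l,m,n$ plus the term obtained by this exchange, and $\sum'$ denotes the sum of the two. Writing $S_1=\partial_1S$ and $J_1=\partial_1J$, we have
\begin{equation}\label{frame}
\begin{gathered}
S_1=\lambda_1l+\lambda_2m,\qquad J_1=\lambda_2l+\lambda_1m,\qquad \zeta^1=\lambda_2m-\lambda_1n,\\
\partial_2\alpha=\frac{m-n}T,\qquad\partial_2\theta=\frac{\lambda_2m+\lambda_1n}{\lambda_1^2-\lambda_2^2},\qquad\div\zeta={\sum}'\,2(m^2-l\,n).
\end{gathered}
\end{equation}
The first component of \eqref{forced} reads
\begin{equation}\label{eqframe}
\gamma(l+n)+G''\lambda_1S_1+h''\lambda_2J_1=f^1 .
\end{equation}
Finally, let
$$q=m^2+tl^2+sn^2,\qquad Q={\sum}'\,\big(\gamma q+th''J_1^2\big).$$
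Since $(tm-sn)^2\le q$, $st(l+n)^2\le q$, $s(m-n)^2\le2q$, $T^2\le4S$ and $sT^2\ge\max\{J,\lambda_1^2\}$, we have, for every $e\in\R^2$,
\begin{equation}\label{bounds}
\gamma|\zeta|^2\le4SQ,\qquad|J||\Delta u|^2\le4SQ,\qquad|e\cdot\nabla^\perp\alpha|^2\le2Q\,[e]^2,
\end{equation}
where $[e]^2=\min\{|e|^2/|J|,\,|Du^{-T}e|^2\}$. The last bound is only used where $J\neq0$.

\begin{lem}\label{first}
Let $\chi=2\eps(S-|J|)^2(2S+|J|)$ and $V=\gamma\zeta+2(P-P_0)\nabla^\perp\alpha-\chi\nabla^\perp\theta$. Then
\begin{equation}\label{divV}
\div V\ge\tfrac12Q-5|f|^2 .
\end{equation}
Moreover, at a.e.\ point and with $C$ depending only on a bound for $(1+|J|)h''(J)$ there,
\begin{equation}\label{coerc}
|\nabla S|^2\le CS\,(Q+|f|^2),\qquad|D^2u|^2\le C(1+S\gamma^{-2})(Q+|f|^2).
\end{equation}
If $h$ is mild, then for all $\eta\in C^\infty_c$
\begin{equation}\label{cacc}
\int\eta^2Q\le C\int|\nabla\eta|^2\big(1+G(S)\big)+C\int\eta^2|f|^2,
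\end{equation}
where $C$ depends only on bounds for $h''$ and for its support.
\end{lem}
\begin{proof}
For $J\ge0$ we have $\partial_S\chi=G''(\lambda_1-\lambda_2)^2$ and $\partial_J\chi=-6\eps(S^2-J^2)$. The corner of $\chi$ is harmless, since $\nabla J=0$ a.e.\ on $\{J=0\}$. By \eqref{frame}, the term of $\div V$ in $l,m,n$ is
$$2\gamma(m^2-l\,n)+2sh''\lambda_2J_1(m-n)+G''S_1\big[\lambda_2m-\lambda_1n-(s-t)(\lambda_2m+\lambda_1n)\big]+E,$$
where
$$E=6\eps(S^2-J^2)\,\frac{(tl+sm)(tm+sn)}{s-t}.$$
We multiply \eqref{eqframe} by $2(tl+sn)$ and add. The terms containing $\gamma$, $h''$ and $G''$ add up to $2\gamma q$, $2th''J_1^2$ and $2tG''S_1^2$ respectively. Hence
\begin{equation}\label{identity}
\div V={\sum}'\,\big(2\gamma q+2th''J_1^2+2tG''S_1^2+E-2f^1(tl+sn)\big).
\end{equation}
With $d=s-t$ we have $S^2-J^2=4d^2(1+d^2)^{-2}S^2$. Also $(tl+sm)^2+(tm+sn)^2\le q$ by convexity. Therefore
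$$|E|\le3\eps S^2\,\frac{4|d|}{(1+d^2)^2}\,q\le\frac{13}{10}\,\gamma q .$$
As $2|f^1(tl+sn)|\le\frac15q+5|f^1|^2$, we obtain \eqref{divV}.

We turn to \eqref{coerc}, and note that $SG''\le2\gamma$. If $t\le\frac12$ then $m^2+n^2\le2q$. Writing \eqref{eqframe} as
$$(\gamma+G''\lambda_1^2+h''\lambda_2^2)\,l=f^1-\gamma n-(G''+h'')Jm,$$
we get $l^2\le C(q+|f|^2)$. If $t\ge\frac12$ then $l^2+m^2+h''J_1^2\le2Q$, and solving \eqref{eqframe} for $n$ gives $n^2\le C(1+S\gamma^{-2})(Q+|f|^2)$. Since $S_1$ does not involve $n$, both estimates follow.

If $h$ is mild then $0\le P-P_0\le C\min\{1,J^2\}$. By \eqref{frame}, $|\chi\,\partial_2\theta|\le C\eps S^{5/2}q^{1/2}$. Together with \eqref{bounds} this gives $|V|^2\le C(1+G(S))Q$. Testing \eqref{divV} with $\eta^2$ and using Young's inequality yields \eqref{cacc}.
\end{proof}

\noindent
From now on in this section $\eps=0$. Multiplying \eqref{forced} by $Du^T$ we get
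\begin{equation}\label{gradP}
\nabla P=Du^T(f-\Delta u)=\div(S\,I-Du^TDu)+Du^Tf,\qquad\nabla Z=\zeta+Du^Tf .
\end{equation}

\begin{proof}[Proof of Theorem \ref{tool}]
Take $\eps=0$ and $f=0$ in \eqref{identity}, whose derivation is pointwise and does not use convexity. Then $\zeta=\nabla(S+P)$, and $(b_{jk})=\operatorname{diag}(t,s)$ in our frame.
\end{proof}

\noindent
When $h$ becomes singular, $P_0$ tends to $-\infty$ and \eqref{cacc} degenerates. The following truncated version does not. For $k>P_0$ let $\omega_k=\min\{1,(Z-k)_+/S\}$, which vanishes for small $Du$, and let $\omega_{P_0}=1$. We define
$$V_k=\omega_k\,\zeta+2(P-k)_+\nabla^\perp\alpha .$$

\begin{lem}\label{second}
For every $k\ge P_0$, with absolute constants,
\begin{equation}\label{divVk}
\div V_k\ge c\,Q\,\one_{\{P\ge k\}}+\Big(c\,\frac{|\zeta|^2+|\nabla Z|^2}S-C|f|^2\Big)\one_{\{Z>k\}} .
\end{equation}
Consequently, for $\eta\in C_c^\infty$,
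\begin{equation}\label{cacck}
\int_{\{P\ge k\}}\eta^2Q+\int_{\{Z>k\}}\eta^2\frac{|\nabla Z|^2}S\le C\int\Big(\omega_k^2S+\frac{(P-k)_+^2}{|J|}\Big)|\nabla\eta|^2+C\int_{\{Z>k\}}\eta^2|f|^2 .
\end{equation}
\end{lem}
\begin{proof}
Almost everywhere on $\{Z\le k\}$ both sides of \eqref{divVk} vanish. Almost everywhere on $\{P\ge k\}$ we have $\div V_k=\div V$, and we use \eqref{divV}, \eqref{bounds} and \eqref{gradP}. For the remaining set, expand by means of \eqref{frame}:
$$S\div\zeta-\nabla S\cdot\zeta+|\zeta|^2={\sum}'\,\big((\lambda_1^2+\lambda_2^2)m^2+\lambda_1^2n^2+\lambda_2^2l^2-\lambda_2(l+n)J_1\big).$$
By \eqref{eqframe}, $-\lambda_2(l+n)J_1\ge-\lambda_2f^1J_1\ge-\lambda_2^2l^2-\lambda_1^2m^2-S|f^1|^2$. Since $\lambda_2^2m^2+\lambda_1^2n^2\ge\frac12|\zeta^1|^2$, we get
\begin{equation}\label{weighted}
\div\frac\zeta S\ge-\frac{|\zeta|^2}{2S^2}-\frac{|f|^2}S .
\end{equation}
On $\{P<k<Z\}$ we have $V_k=(Z-k)\zeta/S$ and $0<Z-k<S$. Thus, by \eqref{gradP},
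$$\div V_k\ge\frac{\nabla Z\cdot\zeta}S-\frac{|\zeta|^2}{2S}-|f|^2\ge\frac{|\zeta|^2}{4S}-3|f|^2,$$
and \eqref{divVk} follows. Testing it with $\eta^2$ and using \eqref{bounds} gives \eqref{cacck}.
\end{proof}

\section{Mild energies}\label{contin}

In this section $h$ is mild. We first add the term $\eps S^3$, which keeps singularities from appearing at infinitely large gradients.

\begin{prop}\label{continuity}
Let $0<\eps\le1$, $\kappa\ge0$ and $g\in L^4$. Every $W^{1,6}$ local minimizer of $\int G(S)+h(J)+\frac\kappa2|u-g|^2$ belongs to $C^1\cap W^{2,2}_{loc}$.
\end{prop}
\begin{proof}
For $\tau\in[0,1]$ and $M\ge1$ let $F_\tau=G(S)+\tau h(J)$ and
$$F_{\tau,M}(\xi)=M^{-6}F_\tau(M\xi)=\eps S^3+M^{-4}S+\tau M^{-6}h(M^2J).$$
These integrands are bounded in $C^3$ on bounded sets, and the last term is quasiconvex. So they satisfy the hypotheses of Lemma \ref{epsreg} with uniform constants, provided that $\xi_0$ is bounded and either $M$ is bounded or $\xi_0$ stays away from $0$.

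A \emph{$\tau$-minimizer} will be a local minimizer of $\int F_\tau(Du)+\frac\kappa2|u-g|^2$ on some open set, for some $\kappa\ge0$ and $g\in L^4$. We call it \emph{free} if $\kappa=0$. A $\tau$-minimizer is $C^1$ if and only if it is in $W^{2,2}_{loc}$. Indeed, $F_\tau-\tau h'(\det\xi_0)\det$ is uniformly convex near any given $\xi_0$, so difference quotients apply locally to $C^1$ minimizers. Conversely, if $Du\in W^{1,2}_{loc}$ then $\fint_{B_r}|Du-(Du)_{B_r}|^6\to0$ at every point. Lemma \ref{epsreg} then applies, after rescaling, to $F_{\tau,M}$ with $M=\max\{1,|(Du)_{B_r}|\}$.

Let $I$ be the set of $\tau$ for which all $\tau$-minimizers are $C^1$, and let $I_0\supset I$ be the set of $\tau$ for which all free $\tau$-minimizers are $C^1$. Since $F_0$ is uniformly convex, difference quotients show that $0\in I_0$. The next two steps imply that $I=I_0$ is open and closed, so that $1\in I$.

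\emph{Step 1: each $\tau\in I_0$ is interior to $I$.} Otherwise there are $\tau_j\to\tau$ and $\tau_j$-minimizers $u_j$ which are not $C^1$ in any neighborhood of $0$. Let $e_j(r)=1+\fint_{B_r}|Du_j|^6$. By nearly minimizing $e_j$ on $(0,r_0]$, we find arbitrarily small $r_j$ such that $e_j(r)\ge\frac12e_j(r_j)$ for $r<r_j$. Set
$$M_j=e_j(r_j)^{1/6},\qquad w_j(x)=\frac{u_j(r_jx)-(u_j)_{B_{r_j}}}{r_jM_j}.$$
Then $w_j$ is bounded in $W^{1,6}(B_1)$ and minimizes a functional $\int F_{\tau_j,M_j}(Dw)+\frac{\kappa_j}2|w-g_j|^2$. Taking $r_j$ small enough, we have $\kappa_j\to0$ and $\kappa_j\|w_j-g_j\|_{L^4}\to0$. Along a subsequence $M_j\to M\in[1,\infty]$ and $w_j\rightharpoonup w$. The usual cut-off comparison shows that $w$ is a local minimizer for $F_{\tau,M}$, where $F_{\tau,\infty}=\eps S^3$, and that the energies converge locally. Each term of the energy is lower semicontinuous, so $w_j\to w$ strongly in $W^{1,6}_{loc}$.

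If $M<\infty$, then $w\in C^1$ because $\tau\in I_0$. If $M=\infty$, then $w$ is $6$-harmonic and so $C^1$ by \cite{Uh}; moreover $\fint_{B_r}|Dw|^6\ge\frac12$ for all $r<1$, whence $Dw(0)\ne0$. In both cases Lemma \ref{epsreg}, with $\xi_0=Dw(0)$, applies to $w_j$ on a small ball for large $j$. This is a contradiction.

\emph{Step 2: $\overline I\subset I_0$.} Let $I\ni\tau_j\to\tau$, let $u$ be a free $\tau$-minimizer, and let $B$ be a ball compactly contained in its domain. Let $u_j$ minimize $\int_BF_{\tau_j}(Dv)+\frac12|v-u|^2$ in $u+W^{1,6}_0(B)$. Any weak limit $v$ satisfies $\int_B F_\tau(Dv)+\frac12|v-u|^2\le\int_B F_\tau(Du)$, so $v=u$. Since $\tau_j\in I$, Lemma \ref{first} applies to $u_j$. For fixed $\eps>0$ the factor $S\gamma^{-2}$ is bounded, so \eqref{coerc} and \eqref{cacc} bound $u_j$ in $W^{2,2}_{loc}(B)$. Hence $u\in W^{2,2}_{loc}(B)$, and therefore $u\in C^1(B)$.
\end{proof}

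\begin{prop}\label{mild}
Let $D$ be bounded and open, $g\in W^{1,2}(\R^2;\R^2)$ and $\kappa\in\{0,1\}$. Then $\cE_h(v;D)+\frac\kappa2\int_D|v-g|^2$ has a minimizer $v\in g+W^{1,2}_0(D)$ which lies in $W^{2,2}_{loc}\cap W^{1,\infty}_{loc}$. If $\kappa=0$, this minimizer is smooth.
\end{prop}
\begin{proof}
Take mollifications $g_\eps\to g$ with $\eps\int_D|Dg_\eps|^6\to0$. Let $v_\eps$ minimize the functional of Proposition \ref{continuity} in $g_\eps+W^{1,6}_0(D)$. We compare $v_\eps$ with $g_\eps+\varphi$ for $\varphi\in C_c^\infty(D)$, and use that $\cE_h$ is continuous on $W^{1,2}$. This shows that the energies of $v_\eps$ are bounded, and that a subsequence converges weakly to a minimizer $v$ of the problem in the statement. It solves \eqref{forced} with $\eps=0$ and $f=\kappa(v-g)\in L^4$.

By \eqref{bounds}, \eqref{coerc} and \eqref{cacc}, the quantity
\begin{equation}\label{class}
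\frac{|\nabla S|^2+|\zeta|^2+|D^2v_\eps|^2}{1+S}
\end{equation}
associated with $v_\eps$ is bounded in $L^1_{loc}$. So $\sqrt{1+S}$ is bounded in $W^{1,2}_{loc}$, hence in every $L^p_{loc}$ with $p<\infty$, and $v_\eps$ is bounded in $W^{2,3/2}_{loc}$. By lower semicontinuity \eqref{class} is locally integrable for $v$ too. In particular $v$ satisfies \eqref{eqframe} and \eqref{gradP} a.e.

The pressure of $v$ is bounded. Let $k\ge k_0=2+2\sup|P|$. On $\{Z>k\}$ we then have $1\le Z/2\le S\le2Z$ and $V_k=(Z-k)\zeta/S$. We claim that \eqref{divVk} holds for $v$. On that set
$$\frac\zeta S=2\sum_i\big(X^i_2\nabla^\perp X^i_1-X^i_1\nabla^\perp X^i_2\big),\qquad X=\frac{Dv}{\max\{1,|Dv|\}}\in W^{1,2}_{loc}\cap L^\infty .$$
Also $\phi_R=\min\{(Z-k)_+,R\}\in W^{1,2}_{loc}\cap L^\infty$. So \eqref{jac} and the pointwise inequality \eqref{weighted} give
$$\div\Big(\phi_R\frac\zeta S\Big)\ge\frac{\nabla Z\cdot\zeta}S\,\one_{\{k<Z<k+R\}}-\Big(\frac{|\zeta|^2}{2S}+|f|^2\Big)\one_{\{Z>k\}} .$$
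The claim follows by dominated convergence as $R\to\infty$. For $w=\sqrt{\max\{Z,k_0\}}$ and $a=\sqrt k$, inequality \eqref{cacck} now gives
$$\int\eta^2|\nabla(w-a)_+|^2\le C\int(w-a)_+^2|\nabla\eta|^2+C\int_{\{w>a\}}\eta^2|f|^2 .$$
Since $f\in L^4$, De Giorgi's theorem \cite[Chapter 7]{Giusti} shows that $w$ is locally bounded. Hence $v\in W^{1,\infty}_{loc}$, and $v\in W^{2,2}_{loc}$ by \eqref{class}. If $\kappa=0$, then $v$ is smooth by Lemma \ref{circles}.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{sect1}

The approximation in this section will also be used for Theorem \ref{main2}, so we let $h$ satisfy any of (H1)--(H3). Let $u$ be a local minimizer, let $D\Subset\Omega$ be open and connected, and let $\kappa\in\{0,1\}$. Let $u_j$ be the minimizer of
$$\cE_{h_j}(w;D)+\frac\kappa2\int_D|w-u|^2,\qquad w\in u+W^{1,2}_0(D),$$
given by Proposition \ref{mild}. It solves \eqref{forced} with $\eps=0$ and $f_j=\kappa(u_j-u)$. From now on the subscript $j$ marks the quantities associated with $u_j$ and $h_j$. In particular $P_j=J_jh_j'(J_j)-h_j(J_j)-c_j$, where $c_j=0$ under (H1) and (H2).

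\begin{prop}\label{limit}
Along a subsequence, and for suitable constants $c_j$ under {\rm(H3)}, the following holds.
\begin{itemize}
\item[(i)] $u_j\to v$ in $W^{1,2}(D)$ and $Du_j\to Dv$ a.e., where $v$ minimizes $\cE_h$ in $u+W^{1,2}_0(D)$. If $\kappa=1$ then $v=u$.
\item[(ii)] $P_j\to P$ a.e., with $P\in L^1_{loc}(D)$. On any open set where $v$ is smooth, $\nabla P=-Dv^T\Delta v$.
\item[(iii)] For each $D'\Subset D$ there is $M$ such that $(Z_j-M)_+\to0$ in $L^2(D')$. In particular $\frac12|Dv|^2+P\le M$ in $D'$.
\item[(iv)] If $\Psi$ is Lipschitz with compact support in $\R^{2\times2}\times\R$, then $\Psi(Du_j,P_j)\rightharpoonup\Psi(Dv,P)$ in $W^{1,2}_{loc}(D)$.
\end{itemize}
\end{prop}
\begin{proof}
The minimum values are at most $\cE_h(u;D)$, so we may assume $u_j\rightharpoonup v$. Lower semicontinuity and monotone convergence give $\int h(\det Dv)\le\liminf\int h_j(J_j)$. Hence
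$$\limsup_j\int_DS_j+\int_Dh(\det Dv)+\frac\kappa2\int_D|v-u|^2\le\cE_h(u;D)\le\cE_h(v;D).$$
This proves (i), and shows that $f_j\to0$ in $L^2$.

By \eqref{gradP}, $\nabla P_j=\div A_j+a_j$, where $A_j$ converges in $L^1(D)$ and $a_j\to0$ in $L^1(D)$. Extend both by zero, and let $N_j$ be the Newtonian potential of $\div(\div A_j+a_j)$. Then $N_j$ converges as a distribution. In $D$ it is a singular integral of $A_j$ plus a Riesz potential of $a_j$, so by the weak type $(1,1)$ inequality it also converges in $L^{1/2}(D)$. The two limits agree on open sets where $v$ is smooth. The functions $P_j-N_j$ are harmonic in $D$, and their gradients converge as distributions, hence locally uniformly. Therefore, after subtracting constants, $P_j$ converges both in $L^{1/2}_{loc}$ and as a distribution. Under (H3) this determines our choice of $c_j$. Under (H1) and (H2) no subtraction is needed, because $P_j$ already converges a.e.\ to the pressure of $v$. This proves (ii), except for the integrability of $P$.

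Call a level $k$ \emph{admissible} if $k\ge0$ under (H1), and if $k\in\R$ otherwise. For admissible $k$ and large $j$, Lemma \ref{second} applies to $u_j$ at all levels from $k$ upward, and
\begin{equation}\label{weight}
(P_j-k)_+^2/|J_j|\le C_k\big(1+(P_j)_+^2\big).
\end{equation}
Under (H1) this holds because $0\le P_j\le CJ_j^2$ where $|J_j|\le1$. In the other cases it follows from
\begin{equation}\label{lowerJ}
J_j\ge c(k)>0\quad\text{on }\{P_j\ge k\}\text{, for large }j.
\end{equation}
To see \eqref{lowerJ}, note that $P_j$ is a nondecreasing function of $J_j$. Under (H2) we have $Jh'(J)-h(J)\to-\infty$ as $J\to0^+$. Under (H3) we have $c_j/j\to0$, because $J_j\to1$ and $P_j$ converges a.e. Hence the value of $P_j$ at $J_j=\frac12$ tends to $-\infty$.

We now prove (iii), using the choice of good circles familiar from planar problems (see \cite{BS} for linear non-uniformly elliptic equations). Fix a ball $B_{2R_0}\Subset D$, let $R_0\le\rho<R\le2R_0$, and put $Y(\rho)=\|(P_j)_+\|_{L^2(B_\rho)}$. Constants will not depend on $j$. By the Cauchy--Schwarz inequality, \eqref{cacck} with $k=0$, and \eqref{weight},
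$$\int_{B_{(\rho+R)/2}}|\nabla(Z_j)_+|\le\frac{C\,(1+Y(R))}{R-\rho}.$$
Since $\int_{B_{2R_0}}|Z_j|^{1/2}\le C$, there is $r\in(\rho,R)$ such that the trace of $Z_j$ on $\partial B_r$ is at most
$$k=C(R-\rho)^{-2}(1+Y(R)).$$
The coefficients of $V_k$ have zero trace on $\partial B_r$, so $\int_{B_r}\div V_k=0$. By Sobolev's inequality and \eqref{divVk},
\begin{equation}\label{maxp}
\|(Z_j-k)_+\|_{L^2(B_r)}\le\Big(\int_{B_r}S_j\Big)^{\frac12}\Big(\int_{B_r}\frac{|\nabla(Z_j-k)_+|^2}{S_j}\Big)^{\frac12}\le C\|f_j\|_{L^2}.
\end{equation}
Now $(P_j)_+\le\min\{(P_j)_+,k\}+(Z_j-k)_+$, and $\int_{B_{2R_0}}|P_j|^{1/2}\le C$. Thus
$$Y(\rho)\le Ck^{3/4}+C\le\tfrac12Y(R)+C(R-\rho)^{-6}+C .$$
The iteration lemma \cite[Lemma 6.1]{Giusti} bounds $Y(3R_0/2)$ uniformly in $j$. With $\rho=R_0$ and $R=3R_0/2$ the level $k$ is then bounded, and \eqref{maxp} gives (iii).

In particular $(P_j)_+$ is bounded in $L^2_{loc}$. Since $P_j$ converges as a distribution, it is bounded in $L^1_{loc}$, and Fatou's lemma completes (ii). By \eqref{cacck} and \eqref{weight}, $Q_j\one_{\{P_j\ge k\}}$ is bounded in $L^1_{loc}$ for each admissible $k$. Where $(Du_j,P_j)$ lies in the support of $\Psi$, we have $P_j\ge k$ for a fixed admissible $k$, and
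$$|D^2u_j|^2+|\nabla P_j|^2\le C(Q_j+|f_j|^2).$$
This follows from \eqref{gradP}, together with \eqref{coerc} under (H1). Under (H2) and (H3) we use \eqref{lowerJ} instead, which bounds $s$ and $t$ from below. This proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Proposition \ref{limit} with $\kappa=1$. Under (H1) we have $P\ge0$, so $(Du,P)$ is locally bounded by (iii). Then $Du\in W^{1,2}_{loc}$ by (iv), and $u$ is smooth by Lemma \ref{circles}.
\end{proof}

\section{Proof of Theorems \ref{main2} and \ref{main3}}\label{sect2}

In this section $h$ satisfies (H2) or (H3). A point is \emph{regular} for a local minimizer if the minimizer is $C^\infty$ with positive Jacobian near it, and \emph{singular} otherwise. On the regular set \eqref{EL} holds; under (H3) one takes $\sigma=P$, by Proposition \ref{limit}(ii). This system, completed by $J=1$ under (H3), is analytic and elliptic in the sense of Douglis and Nirenberg. So minimizers are real analytic on their regular sets \cite{Mo}.

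\begin{lem}\label{partial}
Let $(v,P)$ be a limit as in Proposition \ref{limit}.
\begin{itemize}
\item[(a)] If some set $\{P>-L\}$ has positive upper density at $x_0\in D$, then $x_0$ is regular for $v$. In particular, almost every point is regular.
\item[(b)] If $x_0\in D$ lies on the boundary of a disc $B\subset D$ on which $v$ agrees with a map in $C^\infty(\overline B)$, then $x_0$ is regular.
\item[(c)] If regular points $x_i$ converge to a singular point $x_0\in D$, then $P(x_i)\to-\infty$.
\end{itemize}
\end{lem}
\begin{proof}
We work near $x_0$. Given $L$, let $\psi=(P+L)_+$ and $X=\min\{1,(P+L+1)_+\}Dv$. By Proposition \ref{limit}(iii), $(Dv,P)$ is bounded on $\{P>-L-1\}$, so $\psi$ and $X$ belong to $W^{1,2}\cap L^\infty$ by (iv). On $\{\psi>0\}$ we have $X=Dv$ and $\det Dv\ge c$. Thus Lemma \ref{circles} applies for every $L$, and this gives (a). In (b), $P$ is bounded on $B$ by Proposition \ref{limit}(ii), so (a) applies.

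Suppose that (c) fails. Then $\psi(x_i)\ge2$ for some $L$, along a subsequence. By (a), $\fint_{B(x_0,r)}\psi\to0$ as $r\to0$. So for large $i$ there is $r_i<|x_i-x_0|$ with $\fint_{B(x_i,r_i)}\psi=1$. On the balls $B(x_i,\rho_i)$ of Lemma \ref{circles} the oscillation of $P$ tends to $0$. Indeed, $P$ is a function of $\det Dv$ under (H2), and $P-\sigma$ is constant under (H3). Poincar\'e's inequality then gives $\psi(x_i)\to1$, a contradiction.
\end{proof}

\noindent
We fix a local minimizer $u$, with regular set $\Omega_0$ and singular set $\Sigma_0=\Omega\setminus\Omega_0$. By Lemma \ref{partial} with $\kappa=1$, we have $|\Sigma_0|=0$. The next step is to show that $u(\Sigma_0)$ misses almost every circle.

\begin{lem}\label{good}
Let $D\Subset\Omega$ be open and $y\notin u(\partial D)$. For a.e.\ $\rho\in(0,\dist(y,u(\partial D)))$, the set $\Gamma_\rho=\{x\in D:|u(x)-y|=\rho\}$ is contained in $\Omega_0$.
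\end{lem}
\begin{proof}
Apply Proposition \ref{limit} with $\kappa=1$ on a domain containing $\overline D$, and let $M$ be the constant in (iii) for $D$. Put $W=M+3-P$. Then $W\in L^1(D)$ and $W\ge S+3$.

\emph{Step 1.} We claim that, for every $\varphi\in C_c^\infty(\R^2\setminus u(\partial D))$,
\begin{equation}\label{loglog}
\int_{D\cap\Omega_0}\varphi(u)^2\,J\,\big|Du^{-T}\nabla\log\log W\big|^2<\infty .
\end{equation}
Let $\vartheta(w)=1/\log w$, so that $0<\vartheta''(w)\le3w^{-2}$ for $w\ge3$. Fix $L>3$, and let $\mu$ be the image of the measure $\vartheta''(w)\,dw$ on $[3,L]$ under $w\mapsto k=M+3-w$. Define
$$\beta_0(p)=\mu((-\infty,p]),\qquad\beta_1(p)=\int(p-k)_+\,d\mu(k).$$
We test \eqref{divVk} for $u_j$ with $\eta^2$, where $\eta\in C_c^\infty(D)$, and integrate against $d\mu(k)$. By \eqref{bounds} and Young's inequality, $u_j$ satisfies
\begin{equation}\label{super}
\int_{\Omega_0}\eta^2\beta_0(P)\,\frac JS\,|\Delta u|^2\le C\int\Big(|\nabla\eta|^2\int\omega_k^2S\,d\mu(k)+\frac{\beta_1(P)^2}{\beta_0(P)}\,[\nabla\eta]^2\Big)
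\end{equation}
up to an error that tends to $0$ as $j\to\infty$. Here $C$ is absolute, and $0/0=0$. The integrand on the right converges a.e. By \eqref{lowerJ} it is at most $C_{L,\eta}(1+S_j+(P_j)_+^2)$, which is equi-integrable by Proposition \ref{limit}(i) and (iii). The left side is lower semicontinuous, as one sees by inserting a cut-off function of $(Du_j,P_j)$ and using (iv). So \eqref{super} holds for $u$.

For $u$ the coefficients on the right are bounded, because $\omega_k^2S\le(Z-k)_+$ and $Z\le M$. By density we may therefore take $\eta=\varphi(u)\in W^{1,2}\cap C_c(D)$. Then $|\nabla\eta|^2\le CS$ and $[\nabla\eta]\le C$. Since $Z-k\le w$,
$$S\int\omega_k^2S\,d\mu\le3\int_0^\infty\min\{S,w\}^2\,\frac{dw}{w^2}=6S .$$
As $L\to\infty$, we have $\beta_0(P)\uparrow-\vartheta'(W)=1/(W\log^2W)$ and $\beta_1(P)\uparrow\vartheta(W)$. The quotient $\beta_1/\beta_0$ is the mean of $w-W$ over $[W,L]$ with respect to $\vartheta''dw$, so it also increases with $L$. Hence
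$$\beta_1(P)^2/\beta_0(P)\le\vartheta(W)^2/|\vartheta'(W)|=W .$$
The right side of \eqref{super} is thus at most $C\int_DW$, uniformly in $L$. Let $L\to\infty$. Since $S\le W$, and $\Delta u=Du^{-T}\nabla W$ on $\Omega_0$, we obtain \eqref{loglog}.

\emph{Step 2.} Let $\varrho=|u-y|$. Each $\Gamma_\rho\cap\Omega_0$ is a smooth one-dimensional manifold. For a smooth function $\Lambda$ we have $|\nabla\Lambda\cdot\nabla^\perp\varrho|\le J|Du^{-T}\nabla\Lambda|$. By the coarea formula, \eqref{loglog} and the integrability of $J$, for a.e.\ $\rho$ the manifold $\Gamma_\rho\cap\Omega_0$ has finite length and $\log\log W$ has finite variation along it. So $W$ is bounded on each component. By Lemma \ref{partial}(c), each component is compact, that is, a closed curve. Such a curve covers the circle $\partial B(y,\rho)$ under $u$, so its length is bounded below by the uniform continuity of $u$. Hence there are finitely many components, and $\Gamma_\rho\cap\Omega_0$ is compact.

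Since $|\Sigma_0|=0$, the coarea formula also shows that for a.e.\ $\rho$ the perimeter measure of $\{\varrho<\rho\}$ does not charge $\Sigma_0$. Let $\rho$ have both properties, and suppose that $x\in\Gamma_\rho\cap\Sigma_0$. A small disc around $x$ misses $\Gamma_\rho\cap\Omega_0$, so $\{\varrho<\rho\}$ has zero perimeter in it. By continuity, either $\varrho\ge\rho$ or $\varrho\le\rho$ on this disc. Thus $\rho$ is a local extreme value of $\varrho$, and there are only countably many such values.
\end{proof}

\noindent
On $\Omega_0$ we have $u_z\ne0$. If $U\Subset\Omega$ is a smooth open set with $\partial U\subset\Omega_0$, we let $\ind U$ be the total winding number of $u_z$ along the positively oriented boundary of $U$.

\begin{lem}\label{index}
We have $\ind U\ge0$. If $\ind U=0$, then $U\subset\Omega_0$.
\end{lem}
\begin{proof}
We may assume that $U$ is connected. Apply Proposition \ref{limit} on $U$, this time with $\kappa=0$. The maps $u_j$ are smooth and converge to a minimizer $v$, with limit pressure $P$. Extended by $u$ outside $U$, the map $v$ is a local minimizer in $\Omega$. We apply Lemma \ref{partial}(b) to this extension, on a larger domain and with $\kappa=1$, using exterior tangent discs. It shows that all points of $\partial U$ are regular for $v$. By analyticity, $v=u$ near $\partial U$.

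Consider the inner parallel domains $U_\delta$ for small $\delta>0$. We use Proposition \ref{limit}(iv) with $\Psi(\xi,p)=\phi(\xi,p)\,(1,\xi,p)$, where the cut-off $\phi$ equals $1$ on the values of $(Dv,P)$ near $\partial U$. By Fubini's theorem and Fatou's lemma, there are $\delta$ and a subsequence along which $\Psi(Du_j,P_j)$ converges a.e.\ on $\partial U_\delta$ and is bounded in $W^{1,2}(\partial U_\delta)$. It follows that
$$(Du_j,P_j)\to(Du,P)\quad\text{uniformly on }\partial U_\delta .$$
For large $j$ we thus have $J_j>0$ on $\partial U_\delta$, and the winding number of $(u_j)_z$ there is $\ind U$.

Near any point where $J_j\le0$ we have $h_j''(J_j)=0$, so $u_j$ is harmonic. In particular $(u_j)_z$ is holomorphic near each of its zeros. The non-isolated zeros form an open and closed subset of $U_\delta$, which must be empty. So all zeros are isolated and have positive index. Hence $\ind U\ge0$.

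Now let $\ind U=0$. Then $(u_j)_z$ has no zeros in $U_\delta$. The quotient $\overline{(u_j)_{\bar z}}/(u_j)_z$ has modulus less than $1$ on $\partial U_\delta$, and it is holomorphic near every point where its modulus is at least $1$. By the maximum principle there are no such points, so $J_j>0$ on $\overline{U_\delta}$. We can therefore use the minimum principle of \cite{BOP1}, whose proof we recall. In the notation of Section \ref{apriori} for $u_j$,
$$\div\Big(\big(I+h_j''\,(\cof Du_j)^T\cof Du_j\big)\nabla J_j\Big)=\Delta J_j-\cof Du_j:D\Delta u_j={\sum}'\,2m(l-n).$$
By \eqref{frame} and \eqref{eqframe}, $l=-\lambda_1m/\lambda_2+O(|\nabla J_j|)$ and $n=-l+O(|\nabla J_j|)$. So the right side is at most $C_j|\nabla J_j|$ on $\overline{U_\delta}$, and $J_j$ attains its minimum on $\partial U_\delta$. The same is then true of $P_j$, which is a nondecreasing function of $J_j$. In the limit, $P$ is bounded below in $U_\delta$. By Lemma \ref{partial}(a), $v$ is regular, hence analytic, in all of $U$.

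It remains to show that $u=v$. Let $A$ be the interior of $\{x\in U:u(x)=v(x)\}$, which contains a collar of $\partial U$. If $A\ne U$, some open disc in $A$ has its closure in $U$ and has a boundary point $x_0\notin A$. By Lemma \ref{partial}(b), $x_0$ is regular for $u$. Then $u=v$ near $x_0$ by analyticity, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $D\Subset\Omega$ be open and $y\notin u(\partial D)$. For $\rho$ as in Lemma \ref{good}, the set $U(y,\rho)=\{x\in D:|u(x)-y|<\rho\}$ is smooth and compactly contained in $D$, with boundary $\Gamma_\rho\subset\Omega_0$. Since $J>0$ on $\Gamma_\rho$, each boundary curve covers $\partial B(y,\rho)$ with positive degree. These degrees add up to $\deg(u,D,y)$. In particular,
\begin{equation}\label{posdeg}
\deg(u,D,y)\ge1\qquad\text{for }y\in u(D)\setminus u(\partial D).
\end{equation}

Suppose that $\deg(u,D,y)=1$. Then $\Gamma_\rho$ is a single Jordan curve. Let $e$ be its unit tangent. The derivative of $u$ along the curve is $u_ze+u_{\bar z}\bar e$. It is a positive multiple of $i(u-y)$, so it has winding number $1$. Because $|u_{\bar z}|<|u_z|$, this is also the winding number of $u_ze$, which is $\ind U(y,\rho)+1$. So the index vanishes, and $U(y,\rho)\subset\Omega_0$ by Lemma \ref{index}. We have shown that every point of $u(\Sigma_0\cap D)\setminus u(\partial D)$ has degree at least $2$.

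If $u$ is injective near $x_0$, its local degree there is $\pm1$, and so $x_0\in\Omega_0$. Conversely, $u$ is injective near every regular point. Thus $\Sigma=\Sigma_0$. This proves (a), and all of (b) except the local finiteness.

For that, let $y_1,\dots,y_N$ be distinct points of $u(\Sigma\cap D)\cap B(y,\rho)$. By Lemma \ref{good}, choose disjoint closed discs $\overline B(y_i,\rho_i)\subset B(y,\rho)$ with $\partial U(y_i,\rho_i)\subset\Omega_0$. By Lemma \ref{index}, each $U(y_i,\rho_i)$ has index at least $1$, and $U(y,\rho)\setminus\bigcup_i\overline{U(y_i,\rho_i)}$ has nonnegative index. The index is additive, so $N\le\ind U(y,\rho)$.

Under (H3) the distortion $|Du|^2/J$ is locally integrable. By the theorem of Iwaniec and \v Sver\'ak \cite{IS}, $u$ is locally a homeomorphism followed by a nonconstant holomorphic function. So $u$ is open and its branch set is discrete. This proves (c).
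\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Minimizers exist by the lower semicontinuity noted in Section \ref{approx}. Let $u$ be one. Extended by $u_0$, it is a $W^{1,2}$ map with positive Jacobian a.e.\ near $\overline\Omega$. Hence it is continuous on $\overline\Omega$ and equals $u_0$ on $\partial\Omega$. Its degree is therefore $\pm1$ on $\Omega'$ and $0$ off $\overline{\Omega'}$. By excision and \eqref{posdeg}, the degree is $1$ on $\Omega'$, and $u(\Omega)\subset\overline{\Omega'}$.

By Theorem \ref{main2}, every point of $u^{-1}(\Omega')$ is regular. Since $J>0$ there and the degree is $1$, each point of $\Omega'$ has exactly one preimage. Conversely, a regular point is mapped into the interior of $\overline{\Omega'}$, which is $\Omega'$. So $u$ is an analytic diffeomorphism of $\Omega\setminus\Sigma=u^{-1}(\Omega')$ onto $\Omega'$. Under (H3) the map $u$ is open, so $u(\Omega)\subset\Omega'$ and $\Sigma$ is empty.
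\end{proof}

\end{document}
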